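\documentclass[twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[a4paper]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\git}{/\!\!/}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\title{Roots of Bernstein-Sato polynomials and log canonical models}
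\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $f$ be a regular function on a smooth complex variety. A divisor with numerical data $(N,\nu)$ in a log resolution of $f$ gives a candidate $-\nu/N$ for a root of the Bernstein-Sato polynomial of $f$. We prove that this candidate is a root whenever the divisor survives on the log canonical model of the reduced zero set of $f$. This holds in every dimension, for arbitrary singularities and with no non-resonance hypothesis. It reduces the strong monodromy conjecture to the divisors that the log minimal model program contracts. It also shows that $-n/d$ is a root for every form of degree $d$ in $n$ variables whose projective complement is of log general type, which extends the recent solution of the $n/d$-conjecture for hyperplane arrangements. By passing to quotients, we obtain the same root for semi-invariants of reductive groups without any multiplicity one assumption. In an appendix we prove L\H{o}rincz's conjecture on the Bernstein-Sato polynomials of multiplicity-free tuples.
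\end{abstract}

\section*{Introduction}

Most explicit computations of Bernstein-Sato polynomials (or $b$-functions) rest on an operator supplied by representation theory. This is the case for prehomogeneous vector spaces \cite{saki,kimu}, and for the decompositions obtained by L\H{o}rincz \cite{lor} from a multiplicity one property. That property shows in particular that $-n/d$ is a root for certain semi-invariants of degree $d$ in $n$ variables, and it is observed in \cite[Section 2.2]{lor} that this root occurs in all the cases treated in \cite{kimu}. For a general polynomial no such operator is available, and it is difficult to show that a given number is a root.

Geometry provides candidates. Let $E_j$ be the components of the total transform of $f=0$ in a log resolution. Write $N_j$ for the order of $f$ along $E_j$, and $\nu_j-1$ for the order of the Jacobian. By \cite{kashi,lich}, all roots of $b_f(s)$ have the form $-(\nu_j+k)/N_j$ with $k\geq 0$ an integer. Most of these numbers are not roots. The strong monodromy conjecture of Igusa and Denef--Loeser \cite{dl} predicts that $-\nu_j/N_j$ is a root when it is a pole of the zeta function of $f$.

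The log canonical threshold and the jumping numbers in $(0,1]$ always give roots \cite{elsv}. Loeser proved the conjecture for reduced plane curves \cite{loe1}; see \cite{blanco,tan} for refinements. In higher dimension, he obtained roots from a non-vanishing theorem of Esnault--Viehweg \cite{ev2}, under non-resonance conditions on the numerical data \cite{loe2}. For hyperplane arrangements the problem was reduced in \cite{bmt} to the single root $-n/d$, and this was settled recently by Davis--Yang \cite{dy} and by Wu \cite{wu}. Poles of high order are treated by Esterov \cite{est}.

In this paper we give a criterion that applies to every $f$. Let $D$ be the reduced zero set of $f$ in a smooth variety $X$. The main result is Theorem \ref{thm:main}:
\begin{center}
\emph{If $E_j$ appears on the log canonical model of $(X,D)$, then $-\nu_j/N_j$ is a root of $b_f(s)$.}
\end{center}
In dimension two these are the rupture divisors and the branches of $D$. For an arrangement they are the divisors of the dense edges. The theorem does not settle the monodromy conjecture, since a divisor that is contracted on the log canonical model can still give a pole. We also make no claim about multiplicities of roots.

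The proof chooses an ample $\Q$-divisor lying below the log canonical divisor and agreeing with it along $E_j$. This divisor defines a logarithmic de Rham complex on the resolution. The logarithmic Akizuki--Nakano theorem is then used twice. On $E_j$, it shows that the residue of the volume form is not exact, as in \cite{dm,ev2}. On the whole resolution, it shows that the direct image of the complex has no $\C[s]$-torsion in degree zero. The second use is what carries the residue down to $\DD_X[s]f^s$, and it replaces the non-resonance conditions. Direct images from a resolution go back to \cite{kashi}, and duality for them is also a main tool in \cite{wu}.

Here are two illustrations. Let $g$ be \emph{any} non-zero polynomial in $n$ variables, and put
\[f=x_1\cdots x_n(x_1+\dots+x_n)\cdot g.\]
Then $-n/\mult_0 f$ is a root of $b_f(s)$, however singular $g$ may be (Section \ref{subsec:nd}). Next, let $S,T$ be generic $r\times r$ matrices, and put
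\[\Delta=\det S\cdot\det T\cdot\det(S+T)\cdot\operatorname{disc}\big(\det(uS+vT)\big).\]
If $f$ is any homogeneous semi-invariant of the Kronecker quiver that is divisible by $\Delta$, then $-2r^2/\deg f$ is a root of $b_f(s)$ (Example \ref{ex:kron}). The weight of such an $f$ is not multiplicity-free, so the methods of \cite{lor} do not apply to it.

The plan of the paper is the following. In Section \ref{sec:gen} we introduce divisors of general type and state the vanishing theorem that we need. Section \ref{sec:lat} contains the proof of the main result, its version in several variables (Theorem \ref{thm:multi}), and the consequences for zeta functions. In Section \ref{sec:hom} we turn to homogeneous polynomials (Theorem \ref{thm:nd}) and semi-invariants (Theorem \ref{thm:inv}). In Appendix \ref{app:tuple} we prove, by an independent argument, the conjecture on multiplicity-free tuples made in \cite[Section 1.3]{lor}.

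\begin{notation}
All varieties are complex. We write $X_f$ for the locus $f\neq0$ in $X$, and abbreviate ``simple normal crossings'' to snc. For $\DD$-modules we follow \cite{htt}, but we use right modules.

Let $S$ be a smooth variety, with a compactification $\overline S$ whose boundary $\Delta$ is snc. A \emph{log $k$-canonical form} on $S$ is a section of $k(K_{\overline S}+\Delta)$. We say that $S$ is of \emph{log general type} if, for some $k$, these forms define a generically finite rational map. A point is of log general type. Log forms pull back to log forms. Hence a smooth variety with a dominant, generically finite morphism to a variety of log general type is again of log general type.
\end{notation}

\section{Bernstein-Sato polynomials and divisors of general type}\label{sec:gen}

\subsection{Definition}\label{subsec:def}

Let $X$ be a smooth connected affine variety and $f\in\C[X]$ a non-constant function. The Bernstein-Sato polynomial $b_f(s)$ is the monic polynomial of least degree such that
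\begin{equation}\label{eq:b}
P(s)\cdot f^{s+1}=b_f(s)\,f^s
\end{equation}
for some $P(s)\in\DD(X)[s]$. The local polynomial $b_{f,x}(s)$ is the one obtained on a small affine neighborhood of $x$, and it divides $b_f(s)$. Our results are local, so we assume that $X$ has a nowhere vanishing form $dx$ of top degree.

To treat quotients and several variables at the same time, we work in a wider setting. We fix the following data:
\begin{itemize}
\item a smooth connected variety $U$ of dimension $m$, with a finite morphism $\pi:U\to X_f$;
\item a nowhere vanishing $m$-form $\omega$ on $U$;
\item a formal product $\Phi=f_1^{c_1}\cdots f_r^{c_r}$, where the $f_l$ are units on $U$ and $c_l\in\C$.
\end{itemize}
Unless stated otherwise, $\Phi=1$. Recall that $\pi^*\DD_X$ is the $(\DD_U,\pi^{-1}\DD_X)$-bimodule of differential operators from $\pi^{-1}\OO_X$ to $\OO_U$. Consider the right $\DD(X)[s]$-module
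\[\mathcal N=\Gamma\big(U,\ \Omega^m_U[s]\,\Phi f^s\otimes_{\DD_U}\pi^*\DD_X\big).\]
For an $m$-form $\eta$ on $U$, we write $[\eta]=\eta\,\Phi f^s\otimes1\in\mathcal N$.

\begin{definition}
A polynomial $b(s)$ is \emph{admissible} if $b(s)[\omega]\in[f\omega]\cdot\DD(X)[s]$.
\end{definition}

We call $U=X_f$, $\omega=dx$ the \emph{standard case}. In this case $b_f(s)$ is admissible, as one sees by transposing the operator in (\ref{eq:b}).

\subsection{Models and divisors of general type}\label{subsec:models}

A \emph{model} is a smooth variety $Y$ containing $U$ as a dense open set, such that $\pi$ extends to a projective morphism $\pi:Y\to X$ and $E=Y\setminus U$ is an snc divisor. Since $U$ is proper over $X_f$, the divisor $E$ is the zero set of $f$ on $Y$. In the standard case a model is a log resolution of $f$. We write $E=\sum_jE_j$ and put
\[N_j=\ord_{E_j}f>0,\qquad \nu_j=1+\ord_{E_j}\omega.\]
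Thus $K_Y+E=\sum_j\nu_jE_j$. The components $E_j$, on all models, are the \emph{boundary divisors}. We identify two of them if they define the same valuation. For $k\geq1$ let
\[R_k=H^0\big(Y,k(K_Y+E)\big)=\{\phi\in\C[U]\,:\,\ord_{E_j}\phi\geq-k\nu_j\text{ for all }j\}.\]
Log forms pull back to log forms, so $R_k$ does not depend on the model. It contains $\sigma/\omega^k$ for every log $k$-canonical form $\sigma$ on $U$.

\begin{definition}\label{def:gt}
A boundary divisor $E_i$ is \emph{of general type} if there are $k\geq 1$ and $\phi_0,\dots,\phi_t\in R_k$ such that $\ord_{E_i}\phi_0=-k\nu_i$ and the rational map
\[(\pi,[\phi_0:\dots:\phi_t]):E_i\dashrightarrow X\times\PP^t\]
is generically finite onto its image.
\end{definition}

The property is preserved when $X$ is replaced by an affine open set meeting $\pi(E_i)$.

In the standard case, let $D$ be the reduced zero set of $f$. By \cite{ox}, the pair $(X,D)$ has a unique \emph{log canonical model}. This is a projective birational morphism $Y^c\to X$ with the following property. If $E^c$ is the sum of the strict transform of $D$ and of the exceptional divisors, then $(Y^c,E^c)$ is log canonical and $K_{Y^c}+E^c$ is ample over $X$. The morphism is an isomorphism over $X_f$.

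\begin{lemma}\label{lem:lc}
In the standard case:
\begin{itemize}
\item[(a)] Every component of $E^c$ is of general type.
\item[(b)] A divisor of general type for $f$ is of general type for $fg$, for any $0\neq g\in\C[X]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a model $Y$ dominating $Y^c$. As $(Y^c,E^c)$ is log canonical, the sections of $k(K_{Y^c}+E^c)$ lie in $R_k$. For $k$ sufficiently divisible they generate this line bundle and embed $Y^c$ in $X\times\PP^t$.

(b) Take a model for $fg$ that dominates a model for $f$. Pulling back log forms shows that the space $R_k$ of $f$ is contained in that of $fg$.
\end{proof}

Definition \ref{def:gt} will be used only through the next lemma.

\begin{lemma}\label{lem:ample}
Let $E_i$ be of general type. Then there is a model on which $E_i$ appears, and on it a $\pi$-ample $\Q$-divisor $A=\sum_ja_jE_j$, such that
\[a_j\leq\nu_j\ \text{ for all }j,\qquad a_i=\nu_i.\]
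\end{lemma}

\begin{proof}
Take $\phi_0,\dots,\phi_t$ as in the definition. After adding a high power of $f$ to the list, they have no common zero on $U$. Let $Y_1$ be the normalization, in the function field of $U$, of the closure of the image of $U$ in $X\times\PP^t$. It is projective over $X$, and the preimage of $X_f$ in $Y_1$ is $U$. The center of $E_i$ on $X\times\PP^t$ has dimension $m-1$, so $E_i$ is a divisor on $Y_1$. The functions $\phi_l$ generate a sheaf $\OO_{Y_1}(A_1)$ that is isomorphic to the pull-back of $\OO(1)$. Hence $A_1$ is a Cartier divisor supported off $U$, and it is ample over $X$.

Choose a log resolution $\rho:Y\to Y_1$ of $Y_1\setminus U$ that is a composite of blow-ups with centers off $U$. There is an effective $\rho$-exceptional divisor $G$ with $-G$ ample over $Y_1$. For small rational $\varepsilon>0$, the divisor $A=\frac1k\rho^*A_1-\varepsilon G$ is $\pi$-ample. Its coefficients satisfy
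\[a_j\leq-\tfrac1k\min_l\ord_{E_j}\phi_l\leq\nu_j.\]
Both inequalities are equalities for $j=i$.
\end{proof}

\subsection{A vanishing theorem}

We use the following form of the logarithmic Akizuki--Nakano theorem. It is proved in \cite{ampw}, and belongs to the circle of results of \cite{ev1}.

\begin{theorem}\label{thm:an}
Let $Y$ be a smooth projective variety of dimension $m$ and $E$ an snc divisor. Let $A$ be an ample $\Q$-divisor whose fractional part is supported on $E$. Then
\[H^q\big(Y,\Omega^p_Y(\log E)(-\lceil A\rceil)\big)=0\qquad\text{for }p+q<m.\]
\end{theorem}

\begin{corollary}\label{cor:rel}
Let $Y$ be a model and $A$ a $\pi$-ample $\Q$-divisor supported on $E$. Then
\[R^q\pi_*\big(\Omega^p_Y(\log E)(\lceil A\rceil-E)\big)=0\qquad\text{for }p+q>m.\]
\end{corollary}

\begin{proof}
Embed $Y$ in $X\times\PP^t$ by a multiple of $A$. Take the closure in $\overline X\times\PP^t$, where $\overline X$ is a projective compactification of $X$, and resolve by blow-ups at infinity. We get $\overline\pi:\overline Y\to\overline X$, with $\overline Y$ smooth and $\overline E=\overline Y\setminus U$ snc. After subtracting a small exceptional divisor, the pull-back of $\OO(1)$ gives an extension of $A$ to a $\overline\pi$-ample $\Q$-divisor $\overline A$ supported on $\overline E$.

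Let $H$ be a sufficiently ample divisor on $\overline X$, and put $\mathcal F=\Omega^p_{\overline Y}(\log\overline E)(\lceil\overline A\rceil-\overline E)$. Apply Theorem \ref{thm:an} to $\overline A+\overline\pi^*H$. By Serre duality, $H^q(\overline Y,\mathcal F(\overline\pi^*H))=0$ for $p+q>m$. By Serre vanishing, this is the space of sections of the globally generated sheaf $(R^q\overline\pi_*\mathcal F)(H)$. So that sheaf is zero.
\end{proof}

\section{Logarithmic lattices and residues}\label{sec:lat}

Until Section \ref{subsec:roots}, we fix a model $Y$ and a $\pi$-ample $\Q$-divisor $A=\sum_j a_jE_j$.

\subsection{Logarithmic complexes}\label{subsec:log}

Let $L$ be a line bundle on $Y$ with an integrable connection having logarithmic poles along $E$. We form the complex of right $\DD_Y$-modules
\[M(L)=\Omega_Y^{m+\bullet}(\log E)\otimes L\otimes\DD_Y,\]
placed in degrees $-m,\dots,0$. Its direct image is
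\[C(L)=\pi_+M(L)=R\pi_*\big(\Omega_Y^{m+\bullet}(\log E)\otimes L\otimes\pi^*\DD_X\big).\]
The differential is that of the tensor product connection on $L\otimes\pi^*\DD_X$. As $X$ is affine, we identify the cohomology sheaves $H^kC(L)$ with their modules of global sections. We need three standard facts.
\begin{itemize}
\item[(i)] There is a spectral sequence
\[E_1^{p,q}=R^q\pi_*\big(\Omega^p_Y(\log E)\otimes L\big)\otimes\DD_X\ \Longrightarrow\ H^{p+q-m}C(L).\]
In particular, a global section $\eta$ of $\Omega^m_Y(\log E)\otimes L$ has a class $\eta\otimes1$ in $H^0C(L)$.
\item[(ii)] The complex $M(L)$ has holonomic cohomology. Indeed, for the order filtration its associated graded is the Koszul complex on the symbols of the logarithmic vector fields. These symbols cut out the union of the conormal varieties of the strata of $(Y,E)$.
\item[(iii)] The dual of $M(L)$ is $M(L^\vee(-E))$. This comes from the perfect pairing of $\Omega^p_Y(\log E)$ and $\Omega^{m-p}_Y(\log E)$ into $\Omega^m_Y(E)$; see \cite{cn}.
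\end{itemize}
Projective direct images preserve holonomicity and commute with duality \cite{htt}. So $C(L)$ has holonomic cohomology, and its dual is $C(L^\vee(-E))$.

From now on we take
\[L=\OO_Y(-\lceil A\rceil),\qquad\nabla=d+\sum_lc_l\frac{df_l}{f_l}+s\frac{df}{f}.\]
We write $L[s]$ when $s$ is a variable, and $L_z$ when $s$ is specialized to $z\in\C$. The residue of $\nabla$ along $E_j$ is
\begin{equation}\label{eq:res}
\lceil a_j\rceil+\theta_j+N_js,\qquad\text{where }\theta_j=\sum_lc_l\ord_{E_j}f_l.
\end{equation}
Put $\mathcal H=H^0C(L[s])$. Restriction to the affine variety $U$ gives a map of right $\DD(X)[s]$-modules $\mathcal H\to\mathcal N$, which sends $\eta\otimes1$ to $[\eta]$.

\subsection{Absence of torsion}

The next result says that a relation which holds on $U$ continues to hold across $E$.

\begin{proposition}\label{prop:inj}
The map $\mathcal H\to\mathcal N$ is injective.
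\end{proposition}

\begin{proof}
We first show that $\mathcal H$ has no $\C[s]$-torsion. Fix $z\in\C$. The line bundle $L_z^\vee(-E)$ is $\OO_Y(\lceil A\rceil-E)$. By (i) and Corollary \ref{cor:rel}, the complex $C(L_z^\vee(-E))$ has no cohomology in positive degrees. Duality is exact on holonomic modules, so $C(L_z)$ has no cohomology in negative degrees. The exact sequence
\[H^{-1}C(L_z)\longrightarrow\mathcal H\xrightarrow{\ s-z\ }\mathcal H\]
now shows that $s-z$ is injective on $\mathcal H$.

It remains to show that the kernel of $\mathcal H\to\mathcal N$ is torsion. The module $\mathcal N$ is computed by the same complex as $\mathcal H$, with $L$ replaced by $\OO_Y(*E)$. The sheaf $\OO_Y(*E)$ is the union of a chain of line bundles starting from $L$, in which each step has the form $L'(-E_j)\subset L'$. The quotient of the corresponding complexes is
\[\Omega_Y^{m+\bullet}(\log E)\otimes L'[s]|_{E_j}\otimes\pi^*\DD_X.\]
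Take local coordinates adapted to $E$, with $E_j=\{y=0\}$. On the quotient complex, the Lie derivative along $y\partial_y$ is multiplication by the residue of $L'$ along $E_j$. Here we use that the connection on $\pi^*\DD_X$ has no poles. By Cartan's formula, this multiplication is homotopic to zero. The residue is a non-zero polynomial in $s$, because $N_j>0$. So each quotient becomes acyclic after tensoring with $\C(s)$. Cohomology commutes with localization and with filtered unions, hence $\mathcal H\otimes\C(s)\cong\mathcal N\otimes\C(s)$.
\end{proof}

\subsection{Residues}

Suppose now that $a_i$ is an integer for some $i$. Let $s_0=-(a_i+\theta_i)/N_i$, so that the residue (\ref{eq:res}) along $E_i$ vanishes at $s=s_0$. Put $E'=(E-E_i)|_{E_i}$. Then $L'=L_{s_0}|_{E_i}$ inherits a connection with logarithmic poles along $E'$. Let $C_i$ be the complex defined as in Section \ref{subsec:log} from $(E_i,E',L')$ and the morphism $E_i\to X$.

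The connection on $L_{s_0}\otimes\pi^*\DD_X$ has zero residue along $E_i$. Therefore the Poincar\'e residue maps
\[\Omega^p_Y(\log E)\longrightarrow\Omega^{p-1}_{E_i}(\log E')\]
define, with the usual signs, a morphism $C(L_{s_0})\to C_i$. Composing with the specialization at $s_0$, we get a $\DD(X)$-linear map
\[\Res:\mathcal H\longrightarrow H^0C_i,\qquad \Res(s\cdot u)=s_0\Res(u).\]
A global section $\eta$ of $\Omega^m_Y(\log E)\otimes L$ satisfies $1+\ord_{E_i}\eta\geq a_i$. Its Poincar\'e residue is non-zero exactly when equality holds.

\begin{proposition}\label{prop:res}
For such a section, $\Res(\eta\otimes1)\neq0$ if and only if $1+\ord_{E_i}\eta=a_i$.
\end{proposition}

\begin{proof}
Assume that the Poincar\'e residue $\overline\eta$ of $\eta$ is non-zero; the other direction is clear. It is enough to show that the class of $\overline\eta$ is non-zero over some open subset of $X$. Let $T=\pi(E_i)$, and write $\pi':E_i\to T$ and $\iota:T\to X$ for the two maps. After shrinking $X$, we may assume that $T$ is smooth and non-empty, and that every stratum of $(E_i,E')$ is smooth over $T$. Let $e$ be the relative dimension of $\pi'$.

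The direct image along $\pi'$ is then computed by the relative logarithmic de Rham complex. Since $\iota_+$ is exact, we obtain
\[H^0C_i=\iota_+\Big(\Omega_T^{\dim T}\otimes R^e\pi'_*\big(\Omega^\bullet_{E_i/T}(\log E')\otimes L'\big)\Big).\]
The class of $\overline\eta$ is $u\otimes1$, where $u$ is the relative de Rham class of $\overline\eta$. It is non-zero as soon as $u$ is.

Let $F$ be a fiber of $\pi'$. Because $a_i$ is an integer, $A|_F$ is an ample $\Q$-divisor class whose fractional part is supported on $E'|_F$, and $L'|_F=\OO_F(-\lceil A|_F\rceil)$. By Theorem \ref{thm:an} and base change,
\[R^q\pi'_*\big(\Omega^p_{E_i/T}(\log E')\otimes L'\big)=0\qquad\text{for }p+q<e.\]
So no differential of the Hodge to de Rham spectral sequence reaches the term $(p,q)=(e,0)$. That is, the map
\[\pi'_*\big(\Omega^e_{E_i/T}(\log E')\otimes L'\big)\longrightarrow R^e\pi'_*\big(\Omega^\bullet_{E_i/T}(\log E')\otimes L'\big)\]
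is injective. Hence $u\neq0$.
\end{proof}

\subsection{Roots}\label{subsec:roots}

\begin{proposition}\label{prop:adm}
Let $E_i$ be a boundary divisor of general type, and let $\theta_i$ be as in (\ref{eq:res}). Then every admissible polynomial vanishes at $s_0=-(\nu_i+\theta_i)/N_i$.
\end{proposition}

\begin{proof}
Take $Y$ and $A$ from Lemma \ref{lem:ample}. The $\nu_j$ are integers, so $\lceil a_j\rceil\leq\nu_j$ for all $j$. Hence $\omega$ and $f\omega$ are global sections of $\Omega^m_Y(\log E)\otimes L$.

Suppose that $b(s)[\omega]=[f\omega]\cdot Q(s)$ in $\mathcal N$. By Proposition \ref{prop:inj}, the relation
\[b(s)(\omega\otimes1)=(f\omega\otimes1)\cdot Q(s)\]
holds in $\mathcal H$. Apply $\Res$. We have $1+\ord_{E_i}\omega=a_i$ and $1+\ord_{E_i}(f\omega)>a_i$. By Proposition \ref{prop:res}, the right side goes to zero, and $\Res(\omega\otimes1)\neq0$. So $b(s_0)=0$.
\end{proof}

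\begin{theorem}\label{thm:main}
Let $f$ be a non-constant regular function on a smooth variety $X$, with reduced zero set $D$. Let $E_i$ be a divisor of general type, with numerical data $(N_i,\nu_i)$. For example, $E_i$ can be any component of the boundary of the log canonical model of $(X,D)$. Then $-\nu_i/N_i$ is a root of $b_{f,x}(s)$ for every point $x$ in the image of $E_i$.
\end{theorem}

\begin{proof}
Replace $X$ by a small affine neighborhood of $x$. Then $b_{f,x}(s)$ is admissible in the standard case. Now use Proposition \ref{prop:adm} and Lemma \ref{lem:lc}(a).
\end{proof}

By Lemma \ref{lem:lc}(b), these roots persist under multiplication by an arbitrary function $g\neq0$: the number $-\nu_i/(N_i+\ord_{E_i}g)$ is a root of $b_{fg,x}(s)$. There is also a version for $b$-functions of several variables.

\begin{theorem}\label{thm:multi}
Let $f=f_1\cdots f_r$ with $f_l\in\C[X]$, and let $E_i$ be of general type for $f$. Suppose that
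\[P\cdot f_1^{s_1+1}\cdots f_r^{s_r+1}=b(s_1,\dots,s_r)\,f_1^{s_1}\cdots f_r^{s_r}\]
for some $P\in\DD(X)[s_1,\dots,s_r]$. Then $b$ is divisible by $\nu_i+\sum_l\ord_{E_i}(f_l)\,s_l$.
\end{theorem}

\begin{proof}
Let $(c_1,\dots,c_r)$ be a zero of this linear polynomial, and take $\Phi=\prod_l f_l^{c_l}$ in the standard case. Substituting $s_l=c_l+s$ shows that $b(c_1+s,\dots,c_r+s)$ is admissible. Since $\nu_i+\theta_i=0$, it vanishes at $s=0$ by Proposition \ref{prop:adm}.
\end{proof}

We now relate this to the monodromy conjecture. For a set $J$ of indices, let $E_J^\circ$ be the set of points of $Y$ that lie on $E_j$ exactly for $j\in J$. The local topological zeta function \cite{dl} is
\[Z_{f,x}(s)=\sum_J\chi\big(E_J^\circ\cap\pi^{-1}(x)\big)\prod_{j\in J}\frac1{\nu_j+N_js}.\]
It does not depend on the resolution. The strong topological monodromy conjecture at $x$ asserts that its poles are roots of $b_{f,x}(s)$. The motivic and $p$-adic versions have the same candidates $-\nu_j/N_j$.

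\begin{corollary}\label{cor:smc}
Let $x\in D$.
\begin{itemize}
\item[(a)] Suppose that a candidate pole $s_0$ is not a root of $b_{f,x}(s)$. Then every divisor $E_j$ with $-\nu_j/N_j=s_0$ and $x\in\pi(E_j)$ is contracted on the log canonical model.
\item[(b)] If $(Y^c,E^c)$ is a toroidal embedding without self-intersection, then the strong topological monodromy conjecture holds at $x$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) restates Theorem \ref{thm:main}. For (b), take the resolution given by a regular projective subdivision of the cone complex of $(Y^c,E^c)$. Let $S$ be a stratum of $Y^c$, with cone $\sigma$. Both $N$ and $\nu$ are linear on $\sigma$, the latter because $K_{Y^c}+E^c$ is $\Q$-Cartier and toroidal morphisms are log crepant.

The strata of $Y$ above $S$ are torus bundles over $S$. Only those whose cones have dimension $\dim\sigma$ contribute to the Euler characteristics. So the contribution of $S$ to $Z_{f,x}(s)$ is
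\[\chi(S_x)\int_\sigma e^{-\nu-sN},\]
where $S_x$ is the fiber of $S$ over $x$ and the measure is normalized by the lattice. Triangulate $\sigma$ without adding rays. We see that each pole of the integral comes from a ray of $\sigma$, that is, from a component of $E^c$ containing $S$. Theorem \ref{thm:main} applies to these components when $S_x\neq\emptyset$.
\end{proof}

\begin{remark}
Contracted divisors can give poles and roots. For $f=x_1^2+\dots+x_n^2$ with $n\geq3$, the pair $(X,D)$ is log canonical, and the root $-n/2$ comes from a contracted divisor. Theorem \ref{thm:inv} below recovers roots of this kind when they are explained by a group action.
\end{remark}

\section{Homogeneous polynomials and semi-invariants}\label{sec:hom}

In this section $V$ is a vector space of dimension $n$, and $f\in\C[V]$ is homogeneous of degree $d>0$. We do not assume that $f$ is reduced.

\subsection{The root $-n/d$}\label{subsec:nd}

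\begin{theorem}\label{thm:nd}
Assume that $\PP(V)_f$ is of log general type. Then $-n/d$ is a root of $b_f(s)$. More generally, $-n/(d+\mult_0g)$ is a root of $b_{fg,0}(s)$ for every non-zero $g\in\C[V]$.
\end{theorem}

\begin{proof}
Let $E_0$ be the exceptional divisor of the blow-up of the origin, so that $(N_0,\nu_0)=(d,n)$. Choose non-zero log $k$-canonical forms $\sigma_0,\dots,\sigma_t$ on $\PP(V)_f$ that define a generically finite map. Then the forms $\sigma_l\otimes(df/f)^k$ are log $k$-canonical on $V_f$, and have a pole of order exactly $k$ along $E_0$. Their ratios restrict to the functions $\sigma_l/\sigma_0$ on $E_0=\PP(V)$. Thus $E_0$ is of general type. We conclude by Theorem \ref{thm:main} and Lemma \ref{lem:lc}(b).
\end{proof}

The hypothesis can often be checked from the factors of $f$.

\begin{corollary}\label{cor:torus}
Let $f=f_1^{e_1}\cdots f_r^{e_r}$, with all $e_l\geq1$ and all $f_l$ homogeneous and non-constant. Assume that the map
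\[(f_1,\dots,f_r):V_f\longrightarrow(\C^\times)^r\]
is generically finite onto its image, and that the closure of the image has a one-dimensional stabilizer in $(\C^\times)^r$. Then the conclusions of Theorem \ref{thm:nd} hold.
\end{corollary}

\begin{proof}
Divide by the scalars on both sides. We get a generically finite morphism from $\PP(V)_f$ to a closed subvariety of a torus with finite stabilizer. Such a subvariety is of log general type by Iitaka's theorem \cite{iit}. Hence so is $\PP(V)_f$.
\end{proof}

When the $f_l$ are linear, the two assumptions say that the arrangement is essential and indecomposable. So this case is the $n/d$-conjecture of \cite{bmt}, proved in \cite{dy,wu}. The arrangement $x_1\cdots x_n(x_1+\dots+x_n)$ gives the first example of the Introduction.

\begin{corollary}
Assume that $\PP(V)_f$ is of log general type. If the strong topological monodromy conjecture holds for $f$ at all non-zero points, then it holds at the origin.
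\end{corollary}

\begin{proof}
Use the resolution obtained by blowing up the origin and then resolving the projective hypersurface. It shows that $(n+ds)Z_{f,0}(s)$ is a finite integer combination of functions $Z_{f,x}(s)$ with $x\neq0$. Each $b_{f,x}(s)$ divides $b_f(s)$, which equals $b_{f,0}(s)$ by homogeneity. The only other possible pole is $-n/d$.
\end{proof}

\subsection{Semi-invariants}\label{subsec:inv}

If $f$ is a semi-invariant of a non-abelian reductive group, then $\PP(V)_f$ is usually far from being of log general type. It is enough to impose the condition on the quotient.

Let $G\subset\SL(V)$ be a connected reductive group that fixes $f$. For a semi-invariant of a larger group, one can take $G$ to be the derived subgroup. Put $F=f^{-1}(1)$. Suppose that all points of $F$ have conjugate stabilizers. Then the orbits in $F$ are closed and the stabilizers are reductive. By Luna's theorem \cite{luna}, $F\git G$ is smooth, and $F\to F\git G$ is an \'etale locally trivial bundle with homogeneous fibers.

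\begin{theorem}\label{thm:inv}
Assume that all points of $F$ have conjugate stabilizers in $G$, and that a component of $F\git G$ is of log general type. Then $-n/d$ is a root of $b_f(s)$.
\end{theorem}

\begin{proof}
We construct data $(U,\omega)$ as in Section \ref{subsec:def} for which $b_f(s)$ is admissible.

\emph{The data.} The trace form of $V$ is non-degenerate on the Lie algebra $\mathfrak g$ of $G$, and on the Lie algebra $\mathfrak g_x$ of each stabilizer. It determines a volume element on $\mathfrak g/\mathfrak g_x$ up to sign. The two choices form a $G$-equivariant \'etale double cover of $F$. Let $\widetilde F$ be a component of this cover that lies over the given component of $F\git G$. All points of $\widetilde F$ have stabilizers conjugate to one reductive group $H$. The quotient $S=\widetilde F\git G$ is smooth. It is finite over the given component, so it is of log general type. Put
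\[\widetilde U=\widetilde F\times\C^\times,\qquad U=\widetilde U\git G=S\times\C^\times,\]
and let $z$ be the coordinate on $\C^\times$. The map $\widetilde U\to V_f$, $(y,z)\mapsto zy$, is finite and \'etale, and $f$ pulls back to $z^d$.

By construction, the fibers of $\widetilde U\to U$ carry an invariant volume form $\mu$. In an equivariant local trivialization, $\mu$ is one fixed invariant form $\mu_0$ on $G/H$. As $dx$ is $G$-invariant, we have $dx=\mu\wedge\omega$ for a unique nowhere vanishing top form $\omega$ on $U$. This form is homogeneous of degree $n$ in $z$.

Finally, embed $V\git G$ as a closed subvariety of an affine space $X$, and extend $f$ to $X$. The natural map $\pi:U\to X_f$ is finite.

\emph{Admissibility.} An invariant differential operator $P$ on $\widetilde U$ acts on invariant functions. This defines an operator $\overline P$ on $U$. We denote by a superscript $t$ the transposes with respect to $dx$, $\mu_0$ and $\omega$, and we claim that
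\begin{equation}\label{eq:transp}
\overline{P^t}=(\overline P)^t.
\end{equation}
In a local trivialization, $P=\sum_l P_l\otimes Q_l$, where $P_l$ is an invariant operator on $G/H$ and $Q_l$ is an operator on the base. Then $\overline P=\sum_lP_l(1)Q_l$, and the $P_l(1)$ are constants. So it suffices to show that $P_l(1)=P_l^t(1)$. The form $(P_l(1)-P_l^t(1))\mu_0$ is exact. But $\mu_0$ is not exact, since it has non-zero integral over a compact real form of $G/H$. This proves (\ref{eq:transp}).

Take $P=P(s)$ as in (\ref{eq:b}). By averaging we may assume that it is $G$-invariant, and we lift it to $\widetilde U$. Then $\overline P\cdot f^{s+1}=b_f(s)f^s$. The operator $Q=\overline{P^t}$ restricts to a differential operator of the ring $\C[V]^G$, because $P^t$ is an invariant operator on $V$. Differential operators on a quotient of a polynomial ring lift to the polynomial ring. So there is $\widetilde Q\in\DD(X)[s]$ with $\pi^*\circ\widetilde Q=Q\circ\pi^*$. By (\ref{eq:transp}), in $\mathcal N$ we have
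\[[f\omega]\cdot\widetilde Q=(f^{s+1}\omega)Q\otimes1=(\overline P\cdot f^{s+1})\,\omega\otimes1=b_f(s)[\omega].\]

\emph{The divisor.} The map $\pi$ extends to $S\times\C\to X$. Hence $S\times\{0\}$ defines a boundary divisor, with $N=d$ and $\nu=n$. Let $\sigma_0,\dots,\sigma_t$ be non-zero log $k$-canonical forms on $S$ that define a generically finite map. As in the proof of Theorem \ref{thm:nd}, the forms $\sigma_l\otimes(dz/z)^k$ show that this divisor is of general type. Proposition \ref{prop:adm} gives $b_f(-n/d)=0$.
\end{proof}

\begin{corollary}\label{cor:stable}
Assume that the general $G$-orbit in $V$ is closed and that $\C[V]^G\neq\C$. Then there is a non-constant homogeneous invariant $\Delta$ with the following property: for every non-zero homogeneous invariant $f$ divisible by $\Delta$, the number $-n/\deg f$ is a root of $b_f(s)$.
\end{corollary}

\begin{proof}
By \cite{luna}, the stabilizers are all conjugate over a dense open subset of $\operatorname{Proj}\C[V]^G$. Every variety has a smooth dense open subset of log general type. Choose $\Delta$ so that the locus $\Delta\neq0$ lies in both open sets. If $\Delta$ divides $f$, then each component of $F\git G$ is finite over an open subset of this locus. So Theorem \ref{thm:inv} applies.
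\end{proof}

\subsection{Examples}

\begin{example}
Let $V$ be an irreducible regular prehomogeneous vector space \cite{saki}, with fundamental semi-invariant $f$. The derived group acts transitively on $F$, so $F\git G$ is a point. Theorem \ref{thm:inv} gives the root $-n/d$ noticed in \cite[Section 2.2]{lor}. This case was known. The theorem shows that it and the $n/d$-conjecture are the two extremes of one statement: the quotient is a point in the first, and the group is trivial in the second.
\end{example}

\begin{example}\label{ex:kron}
Let $V$ be the space of pairs $(S,T)$ of $r\times r$ matrices, with the action of $\SL(r)\times\SL(r)$, and let $G$ be the image of this group. The semi-invariants of the Kronecker quiver are generated by the coefficients of the binary form $\det(uS+vT)$. Take $\Delta$ as in the Introduction.

Where $\Delta\neq0$, the matrix $TS^{-1}$ has $r$ distinct eigenvalues, none of them equal to $0$ or $-1$. The stabilizer is a maximal torus in a twisted diagonal copy of $\SL(r)$, and all these tori are conjugate. The projectivized quotient of this locus is the space of $r$ distinct unordered points on $\PP^1\setminus\{0,-1,\infty\}$. It has the finite \'etale cover $M_{0,r+3}$, so it is of log general type. By the proof of Corollary \ref{cor:stable}, $-2r^2/\deg f$ is a root of $b_f(s)$ for every non-zero homogeneous semi-invariant $f$ divisible by $\Delta$.
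\end{example}

\appendix
\section{Multiplicity-free tuples}\label{app:tuple}

Let $G$ be a connected reductive group acting on $V$, and let $f_1,\dots,f_r\in\C[V]$ be linearly independent. Denote by $M_k$ the span of the monomials of degree $k$ in the $f_i$. Following \cite{lrww,lor}, the tuple is \emph{multiplicity-free} if each $M_k$ is an irreducible $G$-module that occurs in $\C[V]$ with multiplicity one.

Let $f_1^*,\dots,f_r^*\in\C[V^*]$ be the dual tuple. The operator $\sum_if_i^*(\partial)f_i$ acts on $M_k$ by a scalar $P(k)$, where $P(s)$ is a polynomial. Let $b_I(s)$ be the Bernstein-Sato polynomial of the ideal $I=(f_1,\dots,f_r)$, in the sense of \cite{bms}. It divides $P(s)$ by \cite[Proposition 3.4]{lrww}, where equality is proved for maximal minors and sub-maximal Pfaffians. Equality in general is conjectured in \cite[Section 1.3]{lor}. Our proof uses inner products of powers, as in the classical theory for $r=1$ (see \cite{gyoja}).

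\begin{theorem}
For every multiplicity-free tuple, $b_I(s)=P(s)$ up to a non-zero constant.
\end{theorem}

\begin{proof}
Let $W$ be a copy of $M_1$, with coordinates $y_1,\dots,y_r$ chosen so that $g=\sum_iy_if_i$ is a $G$-invariant polynomial on $V\times W$. By a theorem of Musta\c{t}\u{a} \cite{mus},
\[b_g(s)=(s+1)\,b_I(s).\]
So it is enough to show that $(s+1)P(s)$ divides $b_g(s)$.

Choose Hermitian structures on $V$ and $W$ that are invariant under a maximal compact subgroup of $G$. We use the inner product on polynomials for which, in unitary coordinates, multiplication by a variable is adjoint to the corresponding partial derivative. We may assume that the $f_i$ are orthonormal and that the $y_i$ are unitary coordinates. The adjoint of multiplication by $g$ is then $\sum_i\partial_{y_i}f_i^*(\partial)$. Since $g^k\in M_k\otimes\C[W]$, this operator sends $g^{k+1}$ to $(k+1)P(k)g^k$. Hence
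\begin{equation}\label{eq:norm}
\|g^{k+1}\|^2=(k+1)P(k)\,\|g^k\|^2.
\end{equation}

Take $Q(s)$ with $Q(s)\cdot g^{s+1}=b_g(s)g^s$. We may assume that $Q(s)$ is $G$-invariant and lowers the degree in $y$ by one. For integers $k\geq0$, the adjoint of $Q(k)$ is $Q^\dagger(k)$, where $Q^\dagger(s)$ is again an invariant differential operator that is polynomial in $s$. So $h_k=Q^\dagger(k)\cdot g^k$ is an invariant in $\C[V]\otimes\C[W]_{k+1}$.

Write $\C[W]_{k+1}=C\oplus C'$, where $C$ is the Cartan component and $C'$ is the sum of the other isotypic components. This sum is orthogonal, and the elements of $C'$ vanish at a highest weight vector $w\in W$. The module $M_{k+1}$ is irreducible and contains the $(k+1)$-st power of a highest weight vector of $M_1$, so it is dual to $C$. By multiplicity one, the invariants in $\C[V]\otimes C$ form a line, which is spanned by $g^{k+1}$. Therefore
\[h_k=c_k\,g^{k+1}+h_k',\qquad\text{with }c_k\in\C\text{ and }h_k'\in\C[V]\otimes C'.\]

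Choose $v\in V$ with $g(v,w)\neq0$. Evaluating at $(v,w)$ gives
\[c_k=\frac{Q^\dagger(k)\cdot g^k}{g^{k+1}}(v,w),\]
which is a polynomial in $k$. Let $c(s)$ be the polynomial with $c(k)=\overline{c_k}$ for all $k\geq0$. Then
\[b_g(k)\,\|g^k\|^2=\langle Q(k)\cdot g^{k+1},g^k\rangle=\langle g^{k+1},h_k\rangle=c(k)\,\|g^{k+1}\|^2.\]
By (\ref{eq:norm}), we get $b_g(s)=c(s)(s+1)P(s)$.
\end{proof}

\end{document}
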